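# A sharp threshold for blow-up in the Davey–Stewartson I equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Davey–Stewartson I equation in Hamiltonian form is shown to be well-posed in the energy space. A sharp condition for global existence is found in terms of the scattering data. The critical mass equals $\sqrt3\,\pi$ and is attained by an explicit stationary solution.

## 1. Introduction

The subject of this paper is the Davey–Stewartson I equation in characteristic coordinates,

$$iu_t+u_{xx}+u_{yy}+(V_1+V_2)u=0,\qquad (x,y)\in\mathbb R^2, \tag{1.1}$$

$$V_1=\int \operatorname{sgn}(y-y')\,\partial_x|u(x,y')|^2\,dy',\qquad V_2=\int \operatorname{sgn}(x-x')\,\partial_y|u(x',y)|^2\,dx'. \tag{1.2}$$

The reflection $x\mapsto -x$ reverses the sign of the nonlinearity, so there is no separate defocusing case. The equation is mass-critical. Its mass is $M$ and its Hamiltonian is $E_1+E_2$, where

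$$M=\iint|u|^2,\qquad E_1=\iint\big(|u_x|^2-\tfrac12V_1|u|^2\big),\qquad E_2=\iint\big(|u_y|^2-\tfrac12V_2|u|^2\big).$$

The equation describes packets of capillary-gravity waves [9]. The relations $\partial_yV_1=2\partial_x|u|^2$, $\partial_xV_2=2\partial_y|u|^2$ determine the mean flow only up to boundary values, and (1.2) is the Hamiltonian choice (see [1]). When the boundary values are instead prescribed on one side, the scattering data evolve linearly. That case was studied by L. P. Nizhnik [20], A. S. Fokas and P. M. Santini [10], and A. S. Fokas and L.-Y. Sung [11].

Methods that do not use scattering theory meet a loss of one derivative in (1.2). They have given, mostly for one-sided boundary conditions, weak solutions of small mass [13], local solutions for data more regular than $H^1$ [17, 15], and global solutions for small, smooth, localized data [16, 8]. Blow-up was observed numerically in [3]. For (1.1)–(1.2), J. Frauendiener, C. Klein, U. Muhammad and N. Stoilov [12] computed a localized stationary solution. They conjectured that such a solution exists and that its mass separates dispersion from blow-up. To our knowledge, this conjecture and well-posedness in $H^1$ have remained open.

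We prove well-posedness in $H^1$ for data of any size. We show that $e^{2it}Q$ is a solution, where

$$Q(x,y)=\frac{\sqrt{e^{M_*}-1}\;R(x)R(y)\,e^{(\mu(x)+\mu(y))/2}}{e^{M_*}-1+(e^{\mu(x)}-1)(e^{\mu(y)}-1)}, \tag{1.3}$$

$$M_*=\sqrt3\,\pi,\qquad R(x)=12^{1/4}(\cosh 2x)^{-1/2},\qquad \mu(x)=2\sqrt3\arctan e^{2x}.$$

The mass of $Q$ is $M_*$. Solutions of smaller mass are global, and they scatter if their variance is finite. Blow-up occurs at every mass $M\ge M_*$, though not for all data. Indeed, global existence holds under the weaker condition $\ell<M_*$, where $\ell\le M$ is determined by the largest singular value of the scattering data. This condition admits arbitrarily large mass.

Our starting point is the scheme of N. Bondarenko [5] for the matrix Sturm–Liouville equation. There, positivity makes the Gelfand–Levitan–Marchenko equation uniquely solvable, a positive matrix built from the reflection data is factored, and two reconstructions of the potential are matched. We apply this scheme with operators in place of matrices, and our two reconstructions run along $x$ and along $y$. The transform itself is that of [20, 10], and the triangular factorization is that of [14]. The new ingredient is a second factorization of the same positive operator. It splits (1.1)–(1.2) into two independent one-dimensional quintic Schrödinger systems with no loss of derivatives. In the scalar case it reduces to the substitution known for the Eckhaus equation [6].

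Section 2 introduces the scattering data, and Section 3 characterizes them. In Section 4 we find their evolution and solve the Cauchy problem. Section 5 contains a sharp inequality for the energy. The main result, Theorem 6.1, is proved in Section 6, where we also describe all blow-up solutions of minimal mass.

We use the following notation. Let $\mathcal H=L^2(\mathbb R_y)$. The symbol $\|\cdot\|$ denotes the norm in $\mathcal H$ and the operator norm, and $\|\cdot\|_2$ denotes the $L^2$ norm in all space variables. For $g,h\in\mathcal H$, the scalar product is $g^*h=\int\bar gh\,dy$, and $gh^*$ is the operator with kernel $g(y)\overline{h(y')}$. Functions on $\mathbb R^2$ are regarded as $\mathcal H$-valued functions of $x$, and $u^\top(x,y)=u(y,x)$. Put

$$X^k=H^k(\mathbb R;\mathcal H),\qquad Y^k=\{f\in X^k: x^kf\in X^0\},\qquad \Sigma^k=\{u: u,u^\top\in Y^k\}.$$

Then $H^k(\mathbb R^2)=\{u:u,u^\top\in X^k\}$, and $\bigcap_k\Sigma^k$ is the Schwartz class. Let $\mathcal V$ be the algebra of Hilbert–Schmidt operators on $\mathcal H$ whose kernels vanish for $y'>y$. The orthogonal projection of a Hilbert–Schmidt operator $B$ onto $\mathcal V$ is denoted by $B_-$. Note that $(B+B^*)_-=B$ for $B\in\mathcal V$.

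## 2. The scattering data

**2.1. Transformation operator.** For $u\in X^0$ put

$$W(x,y)=\int_{-\infty}^y|u(x,y')|^2dy',\qquad m(x)=\|u(x)\|^2,\qquad \Lambda(x)=(u(x)u(x)^*)_-.$$

Then $\Lambda u=Wu$, and $V_1=2W_x-m_x$ for $u\in X^1$. Since $\Lambda\in L^1(\mathbb R;\mathcal V)$, the problem

$$G_x=G\Lambda,\qquad G(-\infty)=I, \tag{2.1}$$

has a unique solution, and $G^{\pm1}-I$ are bounded continuous $\mathcal V$-valued functions. We call

$$F=\mathcal S(u):=Gu\in X^0$$

the *scattering data* of $u$.

**Lemma 2.1.** *The map $\mathcal S$ commutes with the transposition $\top$, with complex conjugation, with multiplication by $e^{i\theta_1(x)+i\theta_2(y)}$ for real $\theta_j$, and with the dilations $u\mapsto\lambda u(\lambda x,\lambda y)$, $\lambda>0$.*

*Proof.* Iteration of (2.1) gives

$$F(x,y)=u(x,y)+\sum_{n\ge1}\int u(x_1,y)\overline{u(x_1,y_1)}\,u(x_2,y_1)\cdots\overline{u(x_n,y_n)}\,u(x,y_n),$$

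with integration over $x_1<\dots<x_n<x$ and $y_n<\dots<y_1<y$. The series converges absolutely almost everywhere, since it converges in $X^0$ when $u$ is replaced by $|u|$. Reading each product from right to left gives the corresponding term of $\mathcal S(u^\top)(y,x)$. The other symmetries hold term by term. ∎

**2.2. Singular values.** For any $F\in X^0$ define

$$\Omega(x)=\int_{-\infty}^xF(x')F(x')^*\,dx'\ge0,\qquad T(x)=I+\Omega(x).$$

Let $s_1\ge s_2\ge\dots$ be the singular values of the integral operator with kernel $F(x,y)$. They are the same for $F^\top$, and $\Omega(+\infty)$ has the eigenvalues $s_j^2$. Put

$$\ell=\log(1+s_1^2).$$

We write $\ell(u)$ when $F=\mathcal S(u)$.

**Lemma 2.2.** *If $F=\mathcal S(u)$, then*

$$GG^*=T,\qquad m=F^*T^{-1}F,\qquad M(u)=\sum_j\log(1+s_j^2). \tag{2.2}$$

*Thus $\ell(u)\le M(u)$, with equality if and only if $F$ has rank at most one.*

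*Proof.* Since $\Lambda+\Lambda^*=uu^*$, we have $(GG^*)_x=FF^*$. This gives the first two relations. The third follows by integrating $\partial_x\log\det T=F^*T^{-1}F=m$. ∎

## 3. Characterization of the scattering data

**3.1. The Gelfand–Levitan–Marchenko equation.** By (2.2), $G^{-1}T=G^*$. Hence for each $x$ the operator $\Phi=G^{-1}-I\in\mathcal V$ satisfies $\Phi+\Omega_-+(\Phi\Omega)_-=0$. In terms of kernels,

$$\Phi(y,y')+\Omega(y,y')+\int_{-\infty}^y\Phi(y,z)\Omega(z,y')\,dz=0,\qquad y'<y. \tag{3.1}$$

**Theorem 3.1.** *The map $\mathcal S$ is a $C^1$ diffeomorphism of $X^0$ onto itself. It restricts to a homeomorphism of each of the spaces $X^k$, $Y^k$, $H^k(\mathbb R^2)$, $\Sigma^k$.*

*Proof.* Let $F\in X^0$. The operator $\Phi\mapsto\Phi+(\Phi\Omega)_-$ on the Hilbert space $\mathcal V$ is at least the identity, because $\operatorname{tr}(\Phi^*\Phi\Omega)\ge0$. So (3.1) has a unique solution. It is a smooth function of $\Omega$, with derivatives bounded on bounded sets of $\Omega\ge0$. In particular $F$ determines $G$, and $\mathcal S$ is injective.

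To prove surjectivity, solve (3.1) and put $G=T(I+\Phi)^*$. Equation (3.1) says that $G\in I+\mathcal V$. The operator $(I+\Phi)G$ is self-adjoint and lies in $I+\mathcal V$, so it equals $I$. Since $\Phi$ is compact, $G=(I+\Phi)^{-1}$, and therefore $GG^*=T$. The function $G(x)$ is absolutely continuous and $G(-\infty)=I$. Put $u=G^{-1}F$. Differentiating $GG^*=T$, we get

$$G^{-1}G_x+(G^{-1}G_x)^*=uu^*.$$

As $G^{-1}G_x\in\mathcal V$, this is (2.1). Thus $F=\mathcal S(u)$.

In the supremum norm, $G$ depends smoothly on $u\in X^0$ by (2.1), and $G^{-1}$ depends smoothly on $F\in X^0$ by (3.1). Hence $\mathcal S^{\pm1}$ are $C^1$.

Let $k\ge1$. If $u\in X^k$, then $\Lambda\in C_b^{k-1}$, so $G\in C_b^k$. If $F\in X^k$, then $\Omega\in C_b^k$, so $G^{-1}\in C_b^k$. In both cases the dependence is continuous. Multiplication by a $C_b^k$ operator function is bounded on $X^k$ and $Y^k$, which settles these spaces. The other two follow from Lemma 2.1. ∎

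**3.2. A second factorization.** For $w\in X^0$ define $K(x)$ and $f=\mathcal T(w)$ by

$$K_x=\tfrac12K\,ww^*,\qquad K(-\infty)=I,\qquad f=Kw. \tag{3.2}$$

As in Lemma 2.2, $KK^*=T$, where $T$ is built from $f$.

**Lemma 3.1.** *The map $\mathcal T$ is a $C^1$ diffeomorphism of $X^0$ and a homeomorphism of $X^k$ and $Y^k$. It commutes with unitary operators on $\mathcal H$. The functions $w$ and $\mathcal T(w)$ take values in the same closed subspaces of $\mathcal H$.*

*Proof.* From (3.2) and $KK^*=T$ we obtain

$$K_x=\tfrac12ff^*T^{-1}K,\qquad K(-\infty)=I, \tag{3.3}$$

so $f$ determines $K$ and $w$. Conversely, given $f$, solve (3.3). Both $KK^*$ and $T$ solve the linear problem

$$Z_x=\tfrac12(ff^*T^{-1}Z+ZT^{-1}ff^*),\qquad Z(-\infty)=I,$$

so they coincide. Then $w=K^{-1}f$ satisfies (3.2). Regularity follows from (3.2) and (3.3) as in Theorem 3.1, and these equations also give the last two assertions. ∎

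Define

$$\mathcal E(w)=\int\big(\|w_x\|^2-\tfrac1{12}\|w\|^6\big)\,dx.$$

**Lemma 3.2.** *Let $u\in X^1$ and $\mathcal S(u)=\mathcal T(w)$. Then $\|w(x)\|^2=m(x)$, $E_1(u)=\mathcal E(w)$, and*

$$(1+M)^{-1}\|u_x\|_2\le\|w_x\|_2\le(1+M)\|u_x\|_2. \tag{3.4}$$

*Proof.* Since $GG^*=KK^*$, the operator $G^{-1}K$ is unitary. It takes $w$ to $u$. It also takes $K^{-1}F_x=w_x+\frac m2w$ to $G^{-1}F_x=u_x+Wu$. Hence

$$\|w_x\|=\|u_x+(W-\tfrac m2)u\|,\qquad \|(W-\tfrac m2)u\|^2=\int_0^m(r-\tfrac m2)^2dr=\tfrac1{12}m^3.$$

Expanding the square and integrating by parts in $x$ gives $E_1(u)=\mathcal E(w)$. Finally, $\sup m\le M^{1/2}\min(\|u_x\|_2,\|w_x\|_2)$ and $\int m^3\le M\sup m^2$. These bounds yield (3.4). ∎

## 4. Evolution of the scattering data

**4.1. Three forms of the equation.** For $f\in X^1$ put $v[f]=-\partial_x(f^*T^{-1}f)=-m_x$. This is a real function in $L^2(\mathbb R)$. It depends continuously on $f$ and does not change when a unitary operator on $\mathcal H$ is applied to $f$. For $w\in X^1$ and $m=\|w\|^2$ define the self-adjoint operator

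$$\Gamma(x)=\frac14\int_{-\infty}^x\big(m\,(ww^*)_x-m_x\,ww^*\big)\,dx'.$$

Along with (1.1) we consider

$$iF_t+\Delta F+\big(v[F](x)+v[F^\top](y)\big)F=0, \tag{4.1}$$

$$if_t+f_{xx}+v[f]f=0, \tag{4.2}$$

$$iw_t+w_{xx}+\tfrac14\|w\|^4w-\Gamma w=0. \tag{4.3}$$

A *solution* of (1.1) or (4.1) on an interval $J$ is a distributional solution in $C(J;H^1(\mathbb R^2))$. For (4.2) and (4.3) we use $C(J;X^1)$. All four nonlinearities map the respective space continuously into $X^0$. For example, $\|V_1u\|_2\le2\|u_x\|_2\sup m$.

**Lemma 4.1.** *Let $f=\mathcal S(u)=\mathcal T(w)\in X^2$, let $v\in L^2(\mathbb R_x)$ be real, and put $\dot f=i(f_{xx}+vf)$. Then*

$$d\mathcal S^{-1}(f)\dot f=i\big(u_{xx}+(2W_x+v)u\big),$$

$$d\mathcal T^{-1}(f)\dot f=i\big(w_{xx}+(m_x+v+\tfrac14m^2)w-\Gamma w\big).$$

*Proof.* A dot will denote the derivative in the direction $\dot f$. Since $v$ is real, $\dot T=i(f_xf^*-ff_x^*)$.

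**1.** Put $p=G^{-1}f_x=u_x+Wu$ and $B=G^{-1}\dot G\in\mathcal V$. From $GG^*=T$ we get $B+B^*=i(pu^*-up^*)$. Hence $B$ is the triangular part of this operator, and

$$Bu=i\Big(Wp-u\int_{-\infty}^y\bar pu\,dy'\Big).$$

Since $G^{-1}f_{xx}=p_x+\Lambda p$,

$$\dot u=G^{-1}\dot f-Bu=i\Big(p_x-Wp+vu+u\int_{-\infty}^y(\bar up+\bar pu)\,dy'\Big).$$

The last integral equals $W_x+W^2$, and $p_x-Wp=u_{xx}+W_xu-W^2u$. This proves the first formula.

**2.** Now put $P=\frac12ww^*$, $p=K^{-1}f_x=w_x+\frac m2w$ and $B=K^{-1}\dot K$. Write $B=C+A$ with $C^*=C$ and $A^*=-A$. From $KK^*=T$,

$$C=\tfrac i2(pw^*-wp^*)=\tfrac i2(w_xw^*-ww_x^*).$$

Differentiating (3.2) gives $B_x=\dot P+[B,P]$ and $B(-\infty)=0$. The skew-adjoint part of this equation is

$$A_x=[C,P]=\tfrac i4\big(m(ww^*)_x-m_xww^*\big),$$

so $A=i\Gamma$. Therefore $\dot w=i(p_x+Pp+vw)-Cw-i\Gamma w$, where

$$p_x=w_{xx}+\tfrac12m_xw+\tfrac12mw_x,\qquad Pp=\tfrac12(w^*w_x)w+\tfrac14m^2w,\qquad Cw=\tfrac i2\big(mw_x-(w_x^*w)w\big).$$

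Adding these terms proves the second formula. ∎

**Lemma 4.2.** *A function $u$ solves (1.1) if and only if $\mathcal S(u)$ solves (4.1). A function $w$ solves (4.3) if and only if $\mathcal T(w)$ solves (4.2).*

*Proof.* Write (1.1) as $u_t=Z_0(u)$ and (4.1) as $F_t=Z_1(F)=i\Delta F+\mathcal N(F)$. Apply Lemma 4.1 with $v=-m_x$ to $F$ and to $F^\top$, and use Lemma 2.1. We obtain $d\mathcal S^{-1}(F)Z_1(F)=Z_0(u)$ for $F=\mathcal S(u)\in H^2$.

Let $F$ be a solution, and let $F_\varepsilon$ be its mollification in space. Then $\partial_tF_\varepsilon=Z_1(F_\varepsilon)+r_\varepsilon$, where $r_\varepsilon=\mathcal N(F)_\varepsilon-\mathcal N(F_\varepsilon)\to0$ in $X^0$, locally uniformly in $t$. For $u_\varepsilon=\mathcal S^{-1}(F_\varepsilon)$ the chain rule gives

$$\partial_tu_\varepsilon=Z_0(u_\varepsilon)+d\mathcal S^{-1}(F_\varepsilon)r_\varepsilon.$$

By Theorem 3.1, the last term tends to zero in $X^0$ and $u_\varepsilon\to\mathcal S^{-1}(F)$ in $H^1$, locally uniformly in $t$. So $\mathcal S^{-1}(F)$ solves (1.1). The other three implications follow by the same argument with $\mathcal S$, $\mathcal T^{-1}$ or $\mathcal T$ in place of $\mathcal S^{-1}$. ∎

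**4.2. The one-dimensional problems.**

**Lemma 4.3.** *For $w_0\in X^1$, equation (4.3) has a unique maximal solution. It depends continuously on $w_0$, and $\|w_x\|_2\to\infty$ at a finite endpoint of its interval of existence. The classes $X^k$ and $Y^k$ persist on this interval. The quantities $\|w\|_2$ and $\mathcal E(w)$ are conserved, and for $w_0\in Y^1$*

$$\frac{d^2}{dt^2}\int x^2\|w\|^2dx=8\,\mathcal E(w). \tag{4.4}$$

*Proof.* We have $\sup\|\Gamma\|\le C\|w\|_{X^1}^4$. The $k$-th derivative of $\Gamma w$ is $\Gamma\partial_x^kw$ plus local quintic terms containing $k$ derivatives in total. By the Gagliardo–Nirenberg inequalities, the nonlinearity is Lipschitz on bounded subsets of $X^k$ and $Y^k$ for $k\ge1$. Its norm in either space is at most $C_k\|w\|_{X^1}^4$ times the norm of $w$ in that space. The contraction principle and Gronwall's inequality give the assertions on existence, uniqueness, continuity and persistence.

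By continuity, it suffices to check the identities for data in $Y^3$. Without the term $\Gamma w$ they are the usual ones for the quintic equation [7]. This term contributes

- $0$ to $\partial_t\|w\|^2$,
- $2\operatorname{Im}(w_x^*\Gamma_xw)$ to $\partial_t\|w_x\|^2$,
- $-w^*\Gamma_xw$ to $\partial_t\operatorname{Im}(w^*w_x)$.

Since $\Gamma_xw=\frac m4\big(mw_x-(w^*w_x)w\big)$, the last two contributions vanish as well. ∎

**Lemma 4.4.** *Let $0\in J$, and let $v_1,v_2\in C(J;L^2(\mathbb R))$ be real. The equations $i\psi_t+\psi_{xx}+v_j\psi=0$ have strongly continuous unitary propagators $U_j(t)$ with $U_j(0)=I$. These depend continuously on $v_j$ in the strong topology, locally uniformly in $t$. A function $F\in C(J;H^1)$ satisfies*

$$iF_t+\Delta F+(v_1(t,x)+v_2(t,y))F=0$$

*if and only if $F=(U_1\otimes U_2)F(0)$. Likewise, $f\in C(J;X^1)$ satisfies $if_t+f_{xx}+v_1f=0$ if and only if $f=(U_1\otimes I)f(0)$.*

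*Proof.* Use the Strichartz estimate $\|e^{it\partial_x^2}\psi\|_{L^4_tL^\infty_x}\le C\|\psi\|_2$ (see [7]). On an interval of length $h$,

$$\|v_j\psi\|_{L^1_tL^2_x}\le h^{3/4}\sup_t\|v_j\|_2\,\|\psi\|_{L_t^4L_x^\infty}.$$

So contraction in $C_tL^2\cap L^4_tL^\infty$ gives $U_j$ and its continuous dependence on $v_j$.

If two solutions of a linear Schrödinger equation with a real potential have their potential terms in $L^1_tL^2$, their scalar product is constant. Indeed, both become absolutely continuous in $L^2$ after the free flow is removed. Together with solvability backward in time, this proves unitarity. Applied to $F$ and $U_1\psi_1\otimes U_2\psi_2$, it gives $F=(U_1\otimes U_2)F(0)$. Conversely, approximate $F(0)$ in $L^2$ by finite sums of products and pass to the limit in distributions. The case of $f$ is the same. ∎

**4.3. The Cauchy problem.** The solution is constructed as follows.

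**Algorithm.** Let $u_0\in H^1(\mathbb R^2)$ be given.

1. Find $F_0=\mathcal S(u_0)$.
2. Solve (4.3) with the data $\mathcal T^{-1}(F_0)$ and $\mathcal T^{-1}(F_0^\top)$. Denote the maximal solutions by $w^1,w^2$ and their intervals by $J_1,J_2$.
3. Form the propagators $U_j$ of the potentials $v_j=-\partial_x\|w^j\|^2$.
4. On $(t_-,t_+)=J_1\cap J_2$, put $F=(U_1\otimes U_2)F_0$ and $u=\mathcal S^{-1}(F)$.

**Theorem 4.1.** *The algorithm gives the unique maximal solution of (1.1)–(1.2) with $u(0)=u_0$. It depends continuously on $u_0\in H^1$, uniformly on compact subintervals of $(t_-,t_+)$. The classes $H^k$ and $\Sigma^k$ persist. All singular values $s_j$, and the quantities $M$, $\ell$, $E_1$, $E_2$, are conserved. If $t_\pm$ is finite, then $\|\nabla u(t)\|_2\to\infty$ as $t\to t_\pm$.*

*Proof.* Put $f^j=\mathcal T(w^j)$. By Lemmas 4.2 and 4.4, $f^1=(U_1\otimes I)F_0$ and $f^2=(U_2\otimes I)F_0^\top$. Hence

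$$F=(I\otimes U_2)f^1,\qquad F^\top=(I\otimes U_1)f^2. \tag{4.5}$$

The operators in (4.5) are unitary and act only in $\mathcal H$. So $F$ is continuous with values in $H^1$, and $v[F]=v_1$, $v[F^\top]=v_2$. By Lemma 4.4, $F$ solves (4.1). Thus $u$ solves (1.1).

Conversely, let $u$ be any solution on an interval $J\ni0$. Put $F=\mathcal S(u)$, and let $U_1,U_2$ be the propagators of $v[F]$ and $v[F^\top]$. Then $F=(U_1\otimes U_2)F_0$. The function

$$(U_1\otimes I)F_0=(I\otimes U_2^{-1})F$$

belongs to $C(J;X^1)$ and has the same potential $v[\cdot]$ as $F$. It therefore solves (4.2). By Lemmas 4.2 and 4.3, it equals $f^1$, and $J\subset J_1$. The same holds in the variable $y$. This proves uniqueness and maximality.

Continuous dependence and persistence follow from (4.5), Theorem 3.1 and Lemmas 3.1, 4.3, 4.4. The singular values are conserved because $U_1,U_2$ are unitary. Finally, (4.5) gives

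$$\mathcal T^{-1}(F)=(I\otimes U_2)w^1,\qquad \mathcal T^{-1}(F^\top)=(I\otimes U_1)w^2.$$

So Lemmas 3.2 and 4.3 yield the conservation of $E_j=\mathcal E(w^j)$ and the last assertion. ∎

*Remark 4.1.* Taking $v=0$ in Lemma 4.1 gives the one-sided condition $V_1=2W_x$, with the analogous $V_2$. Then $F$ solves the free Schrödinger equation, in agreement with [10, 20], and all solutions are global. The blow-up found below is caused by the boundary condition (1.2).

## 5. A sharp inequality

**Theorem 5.1.** *Let $w\in X^1$, and let $\ell$ be computed from $\mathcal T(w)$. Then*

$$\int\|w\|^6dx\le\frac{4\ell^2}{\pi^2}\int\|w_x\|^2dx. \tag{5.1}$$

*Consequently, $\mathcal E(w)\ge(1-\ell^2/M_*^2)\|w_x\|_2^2$.*

*Remark 5.1.* For scalar $w$ this is the sharp Gagliardo–Nirenberg inequality [21], and the use of the accumulated mass as a variable is due to R. Benguria and M. Loss [2]. The small-amplitude limit of (5.1) is the one-dimensional kinetic Lieb–Thirring inequality with the sharp constant. As we recall, L. Read and M. R. Schulz recently proved that linear inequality by a matrix version of the argument of [2]. We have not been able to consult their work, and we claim neither the linear inequality nor that idea. The proof below is self-contained.

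*Proof.* **Step 1.** Let $\Pi_n\to I$ be orthogonal projections of finite rank in $\mathcal H$. By Lemma 3.1, $\mathcal T^{-1}(\Pi_n\mathcal Tw)\to w$ in $X^1$, and the projection does not increase $\ell$. So we may assume that $\mathcal H$ is finite-dimensional and that $\ell>0$.

The matrix $D=K^*K$ has the same spectrum as $T$, so its eigenvalues are $e^{\lambda_i}$ with $0\le\lambda_i\le\ell$. By (3.2),

$$D_x=\tfrac12(ww^*D+Dww^*).$$

Fix $a,b>0$ with $2a\ell+b<\pi$. The function $\varphi(r)=-\frac a2\cot(ar+b)$ is smooth and increasing on $[0,2\ell]$. Put

$$q(x)=(w\otimes w)^*\,\varphi\big(\log(D\otimes D)\big)\,(w\otimes w).$$

This function is locally absolutely continuous and tends to zero as $x\to\pm\infty$.

**Step 2.** Fix $x$ and an orthonormal eigenbasis of $D(x)$. Let $w_i$ and $w_i'$ be the components of $w(x)$ and $w_x(x)$, and put

$$n_i=|w_i|^2,\qquad c_{ij}=\varphi(\lambda_i+\lambda_j),\qquad h_j=\sum_ic_{ij}n_i.$$

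In an eigenbasis, the derivative of a function of a Hermitian matrix is obtained by multiplying the entries of the derivative of the matrix by divided differences of the function [4, Theorem V.3.3]. We have $(D_x)_{ik}=\frac12(e^{\lambda_i}+e^{\lambda_k})w_i\bar w_k$, and the two factors of $D\otimes D$ contribute equally. Therefore

$$q'=4\operatorname{Re}\sum_jh_j\overline{w_j'}w_j+\sum_{i,j,k}(c_{ij}-c_{kj})\coth\frac{\lambda_i-\lambda_k}2\;n_in_jn_k,$$

where coefficients with $\lambda_i=\lambda_k$ are understood as limits.

Now use $|w_j'|^2+4h_j\operatorname{Re}(\overline{w_j'}w_j)\ge-4h_j^2n_j$, the monotonicity of $\varphi$, and $r\coth r\ge1$. We obtain

$$\|w_x\|^2+q'\ge\sum_{i,j,k}\Big(2\,\frac{c_{ij}-c_{kj}}{\lambda_i-\lambda_k}-4c_{ij}c_{kj}\Big)n_in_jn_k. \tag{5.2}$$

**Step 3.** Put $\theta=a(\lambda_i+\lambda_j)+b$, $\theta'=a(\lambda_k+\lambda_j)+b$ and $\delta=\theta-\theta'$. Then $\theta,\theta'\in(0,\pi)$ and $|\delta|<\pi/2$. The bracket in (5.2) equals

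$$\frac{a^2\sin\delta}{\delta\sin\theta\sin\theta'}-a^2\cot\theta\cot\theta'=a^2+a^2\,\frac{\delta^{-1}\sin\delta-\cos\delta}{\sin\theta\sin\theta'}\ge a^2.$$

Thus $\|w_x\|^2+q'\ge a^2\|w\|^6$. Integrate over $\mathbb R$ and let $a\to\pi/(2\ell)$. This gives (5.1). The last assertion follows because $M_*^2=3\pi^2$. ∎

## 6. Global existence and blow-up

**6.1. Main theorem.**

**Theorem 6.1.** *Let $u$ be the maximal solution of (1.1)–(1.2) with data $u_0\in H^1(\mathbb R^2)$, and let $M_*=\sqrt3\,\pi$.*

*(a) Suppose that $\ell(u_0)<M_*$, which holds in particular if $M(u_0)<M_*$. Then $u$ is global and bounded in $H^1$. If $u_0\in\Sigma^1$, then $e^{-it\Delta}u(t)$ converges in $\Sigma^1$ as $t\to\pm\infty$. If $u_0\in\Sigma^2$, then $\|u(t)\|_{L^\infty}\le C(1+|t|)^{-1}$.*

*(b) Suppose that $u_0\in\Sigma^1$ and $\min(E_1,E_2)<0$. Then $t_-$ and $t_+$ are finite, and both $\|\nabla u(t)\|_2$ and $\|u(t)\|_{L^\infty}$ tend to infinity as $t\to t_\pm$.*

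*(c) For every $c\ge M_*$ there is a Schwartz function $u_0$ with $\ell(u_0)=M(u_0)=c$ and $t_+<\infty$.*

*Proof of (a).* The number $\ell$ is the same for $F$ and $F^\top$, and it is conserved. Theorem 5.1, Lemma 3.2 and the conservation of $E_1,E_2$ bound $\|\nabla u(t)\|_2$. So $u$ is global by Theorem 4.1.

Let $u_0\in\Sigma^k$ with $k\ge1$. Write $z=(x,y)$ and consider the pseudo-conformal transformation

$$\tilde u(\tau,z)=\tau^{-1}e^{i|z|^2/(4\tau)}\,\overline{u(1/\tau,z/\tau)},\qquad\tau>0. \tag{6.1}$$

It is an involution and preserves the free equation. The map $|u|^2\mapsto V_1+V_2$ is linear and commutes with dilations. Hence $\tilde u$ is a solution of (1.1), continuous with values in $\Sigma^k$. By Lemma 2.1, $\ell(\tilde u)=\ell(u)<M_*$. By what we have just proved, $\tilde u$ extends to $C(\mathbb R;\Sigma^k)$.

For $k=2$ the function $\tilde u$ is bounded on $[0,1]\times\mathbb R^2$, which gives the decay of $u$. The formula for the free propagator shows that

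$$e^{-it\Delta}u(t)=\mathcal J\big(e^{-i\Delta/t}\tilde u(1/t)\big),\qquad (\mathcal J\psi)(z)=\frac i{4\pi}\int e^{iz\cdot z'/2}\,\overline{\psi(z')}\,dz'.$$

The map $\mathcal J$ is continuous on $\Sigma^1$, so the left-hand side tends to $\mathcal J\tilde u(0)$ as $t\to+\infty$. Negative times are treated by the symmetry $u(t)\mapsto\bar u(-t)$.

*Proof of (b).* If $E_j<0$, then (4.4) shows that $J_j$ is bounded. So $t_\pm$ are finite, and $\|\nabla u\|_2\to\infty$ by Theorem 4.1.

Suppose, for definiteness, that $\kappa(t)=\|w^1_x\|_2\to\infty$ as $t\to t_+$. Since $\int m^3=12(\kappa^2-E_1)$, we have $\sup m\ge c_1\kappa$ near $t_+$. Also

$$\big|\sqrt{m(x)}-\sqrt{m(x')}\big|\le\kappa|x-x'|^{1/2}.$$

Hence some strip $|x-x(t)|\le c_2/\kappa$ carries mass at least $c_3>0$. By (4.4) for $w^2$, the integral $\iint y^2|u|^2$ stays bounded. So mass $c_3/2$ lies in a rectangle of area $O(1/\kappa)$, and $\|u\|_{L^\infty}^2\ge c_4\kappa\to\infty$. The endpoint $t_-$ is treated in the same way. ∎

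Part (c) is proved in the next subsection.

**6.2. Data of rank one.** Consider the scalar quintic equation

$$iw_t+w_{xx}+\tfrac14|w|^4w=0. \tag{6.2}$$

The function $R$ in (1.3) satisfies $R''+\frac14R^5=R$, $\mu'=R^2$, $\|R\|_2^2=M_*$ and $\mathcal E(R)=0$.

**Theorem 6.2.** *Let $w_1,w_2$ be $H^1(\mathbb R)$ solutions of (6.2) with the same mass $M>0$, and let $\mu_j(t,x)=\int_{-\infty}^x|w_j|^2dx'$. Then*

$$u=\frac{\sqrt{e^M-1}\;w_1(t,x)\,w_2(t,y)\,e^{(\mu_1(t,x)+\mu_2(t,y))/2}}{e^M-1+(e^{\mu_1(t,x)}-1)(e^{\mu_2(t,y)}-1)} \tag{6.3}$$

*solves (1.1)–(1.2), and its maximal interval is the intersection of those of $w_1$ and $w_2$. Moreover, $\ell(u)=M(u)=M$ and $E_j(u)=\mathcal E(w_j)$. Every solution with $\ell(u)=M(u)>0$ has this form.*

*Proof.* Let $g\in\mathcal H$ be a unit vector. For $w=w_1(x)g$ we have $\Gamma=0$, so (4.3) becomes (6.2). Also $\mathcal T(w)=f_1g$, where $f_j=w_je^{\mu_j/2}$ and $\int_{-\infty}^x|f_j|^2=e^{\mu_j}-1$. By Lemma 3.1, the map $w_j\mapsto f_j$ is a bijection of $H^1(\mathbb R)$.

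Thus the rank-one data in $H^1$ are exactly the functions $F=f_1(x)f_2(y)/\sqrt{e^M-1}$ with $\|w_1\|_2^2=\|w_2\|_2^2=M$. In the algorithm, the two factors evolve separately according to (6.2).

It remains to invert $\mathcal S$. Here $\Omega=\alpha gg^*$, with $\alpha=e^{\mu_1(x)}-1$ and $g=f_2/\sqrt{e^M-1}$. Put $\beta(y)=\int_{-\infty}^y|g|^2$. The solution of (3.1) is

$$\Phi(y,y')=-\frac{\alpha\,g(y)\overline{g(y')}}{1+\alpha\beta(y)},\qquad y'<y.$$

Hence $u=(I+\Phi)F=F/(1+\alpha\beta)$, which is (6.3). The remaining assertions follow from Lemmas 2.2 and 3.2. ∎

*Proof of Theorem 6.1(c).* For $c>M_*$, take $w_1(0)=w_2(0)=(c/M_*)^{1/2}R$ in (6.3). Then $u_0$ is a Schwartz function and $E_j<0$, so part (b) applies.

For $c=M_*$, take $w_1=w_2=e^{it}R$, which gives $u=e^{2it}Q$. Its transform (6.1) is $\tau^{-1}e^{i(|z|^2-8)/(4\tau)}Q(z/\tau)$. This solution blows up as $\tau\downarrow0$. It remains to reverse and shift time. ∎

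**Corollary 6.1.**

*(i) The function $e^{2it}Q$ is a solution of mass $M_*$, and $0<Q\le Ce^{-|x|-|y|}$. The solution with data $\lambda Q$ scatters for $0<\lambda<1$ and blows up in finite time for $\lambda>1$.*

*(ii) Every nonzero standing wave $e^{i\omega t}\psi$ with $\psi\in\Sigma^1$ has mass at least $M_*$. Equality holds only if, up to a constant phase and translations, $\psi=\sqrt{\lambda_1\lambda_2}\,Q(\lambda_1x,\lambda_2y)$ with $\lambda_j>0$.*

*(iii) Every solution with $M=M_*$ and $t_+<\infty$ has the form (6.3). Up to phase, scaling, translations and Galilean transformations, $w_1$ or $w_2$ equals*

$$(t_+-t)^{-1/2}\exp\Big(\frac{i(4-x^2)}{4(t_+-t)}\Big)R\Big(\frac{x}{t_+-t}\Big). \tag{6.4}$$

*Proof.* (i) The first assertion follows from Theorem 6.2 and (1.3). Since $E_j(Q)=0$ and $Q=Q^\top$, we have $E_j(\lambda Q)=\lambda^2(1-\lambda^2)\|Q_x\|_2^2$. Now apply Theorem 6.1.

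(ii) By (4.4), $E_1=E_2=0$. So $M\ge\ell\ge M_*$ by Theorem 5.1. If $M=M_*$, Theorem 6.2 applies, and each $w_j(0)$ has mass $M_*$ and zero energy. Such functions are exactly $e^{i\theta}\sqrt\lambda\,R(\lambda(x-x_0))$ (see [21, 7]).

(iii) By Theorem 6.1(a), $\ell\ge M_*=M$, so Theorem 6.2 applies. One of $w_1,w_2$ is then an $H^1$ solution of (6.2) of mass $M_*$ that blows up at $t_+$. By F. Merle's theorem [18], every such solution equals (6.4) up to the listed symmetries. ∎

*Remark 6.1.* By Theorem 3.1, any finite set of singular values is realized by a Schwartz function. Taking many small ones, we obtain from (2.2) data of arbitrarily large mass that satisfy Theorem 6.1(a). We do not determine the behavior of every solution with $\ell\ge M_*$, and we prove scattering only for finite variance.

*Remark 6.2.* Solutions of (6.2) with negative energy and mass slightly above $M_*$ blow up with $\|w_x\|_2^2\asymp\log|\log(t_+-t)|/(t_+-t)$ (see [19]). By (6.3) with $w_1=w_2$ and by (3.4), the same rate occurs for $\|\nabla u\|_2^2$. So the pseudo-conformal rate is not the only one.

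## References

[1] M. J. Ablowitz, S. V. Manakov, C. L. Schultz, On the boundary conditions of the Davey–Stewartson equation, Phys. Lett. A 148 (1990).

[2] R. D. Benguria, M. Loss, Connection between the Lieb–Thirring conjecture for Schrödinger operators and an isoperimetric problem for ovals on the plane, Contemp. Math. 362 (2004).

[3] C. Besse, C. H. Bruneau, Numerical study of elliptic-hyperbolic Davey–Stewartson system: dromions simulation and blow-up, Math. Models Methods Appl. Sci. 8 (1998).

[4] R. Bhatia, Matrix Analysis, Springer, 1997.

[5] N. Bondarenko, Inverse scattering on the line for the matrix Sturm–Liouville equation, arXiv preprint, 2015.

[6] F. Calogero, S. De Lillo, The Eckhaus PDE $i\psi_t+\psi_{xx}+2(|\psi|^2)_x\psi+|\psi|^4\psi=0$, Inverse Problems 3 (1987).

[7] T. Cazenave, Semilinear Schrödinger Equations, Amer. Math. Soc., 2003.

[8] H. Chihara, The initial value problem for the elliptic-hyperbolic Davey–Stewartson equation, J. Math. Kyoto Univ. 39 (1999).

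[9] A. Davey, K. Stewartson, On three-dimensional packets of surface waves, Proc. Roy. Soc. London A 338 (1974).

[10] A. S. Fokas, P. M. Santini, Dromions and a boundary value problem for the Davey–Stewartson 1 equation, Physica D 44 (1990).

[11] A. S. Fokas, L.-Y. Sung, On the solvability of the N-wave, Davey–Stewartson and Kadomtsev–Petviashvili equations, Inverse Problems 8 (1992).

[12] J. Frauendiener, C. Klein, U. Muhammad, N. Stoilov, Numerical study of Davey–Stewartson I systems, Stud. Appl. Math. 149 (2022).

[13] J.-M. Ghidaglia, J.-C. Saut, On the initial value problem for the Davey–Stewartson systems, Nonlinearity 3 (1990).

[14] I. C. Gohberg, M. G. Krein, Theory and Applications of Volterra Operators in Hilbert Space, Amer. Math. Soc., 1970.

[15] N. Hayashi, Local existence in time of solutions to the elliptic-hyperbolic Davey–Stewartson system without smallness condition on the data, J. Anal. Math. 73 (1997).

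[16] N. Hayashi, H. Hirata, Global existence and asymptotic behaviour in time of small solutions to the elliptic-hyperbolic Davey–Stewartson system, Nonlinearity 9 (1996).

[17] F. Linares, G. Ponce, On the Davey–Stewartson systems, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993).

[18] F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schrödinger equations with critical power, Duke Math. J. 69 (1993).

[19] F. Merle, P. Raphaël, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schrödinger equation, J. Amer. Math. Soc. 19 (2006).

[20] L. P. Nizhnik, Inverse Scattering Problems for Hyperbolic Equations (in Russian), Naukova Dumka, Kiev, 1991.

[21] M. I. Weinstein, Nonlinear Schrödinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983).
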